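\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Stability of Fourier--Mukai Transforms]{Gieseker Stability and Slope Stability of Fourier--Mukai Transforms over Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yoshioka proved that on an abelian surface the Fourier--Mukai transform preserves stability after a sufficiently positive twist. We solve the corresponding problem in every dimension. A pure sheaf $E$ on a polarized abelian variety $(A,L)$ is Gieseker stable if and only if the transform of $E\otimes L^k$ is a slope stable vector bundle for $k\gg0$. Consequently, Gieseker polystability on any complex projective scheme is equivalent to the existence of a Hermitian-Einstein metric on an associated vector bundle. Using an asymptotic expansion for the curvature of the $L^2$-metric, we also show that for other polarizations the J-equation enters the answer.
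\end{abstract}

\maketitle

\section{Introduction}

Let $(A,L)$ be a polarized complex abelian variety of dimension $n$ and let $E$ be a coherent sheaf on $A$. For $k\gg0$ the spaces $H^0(E\otimes L^k\otimes\xi)$, $\xi\in\wh A=\Pic^0(A)$, form a vector bundle $\wh E_k$ on $\wh A$, the Fourier--Mukai transform of $E\otimes L^k$. If $E$ is a line bundle on a curve in its Jacobian, then $\wh E_k$ is a Picard bundle, and it is stable by theorems of Kempf and of Ein and Lazarsfeld (\cite{K}, \cite{EL}). On abelian surfaces the transform can destroy stability, but Yoshioka proved that it preserves stability after a large twist (\cite{Y1}, \cite{Y2}). To our knowledge it has remained open whether stability of $E$ implies stability of $\wh E_k$ when $n\geq3$. We answer this question for all $n$ and for sheaves of any support.

\begin{thm}\label{thm1}
Let $\mathcal B$ be a bounded family of pure sheaves of dimension $d\geq1$ on $A$. There exists $k_0$ such that the following holds for all $k\geq k_0$ and $E\in\mathcal B$. The sheaf $E$ is Gieseker stable (resp.\ semistable, polystable) with respect to $L$ if and only if the vector bundle $\wh E_k$ is slope stable (resp.\ semistable, polystable) with respect to the polarization dual to $L$.
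\end{thm}

One can take $\mathcal B$ to be a single sheaf, or all semistable sheaves with a given Hilbert polynomial. A torsion-free sheaf of rank one on a subvariety is Gieseker stable. Hence every subvariety of $A$ of positive dimension, singular or not, has stable Picard bundles $\wh{(\OO_Y)}_k$ for $k\gg0$.

The theorem also has a consequence for sheaves on an arbitrary projective scheme, viewed as sheaves on $\mathbb P^n$. Let $C$ be an elliptic curve and consider the Galois cover
$$f:A=C^n\longrightarrow(\mathbb P^1)^n\longrightarrow\operatorname{Sym}^n\mathbb P^1=\mathbb P^n,\qquad L=f^*\OO(1).$$

\begin{cor}\label{cor1}
Let $E$ be a pure sheaf of positive dimension on $\mathbb P^n$. Choose coordinates so that no component of its support lies in the branch divisor of $f$. Then, for $k\gg0$, $E$ is Gieseker polystable if and only if the vector bundle $\wh{(f^*E)}_k$ admits a Hermitian-Einstein metric.
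\end{cor}

We call a subsheaf of $\wh E_k$ \emph{induced} if it equals $\wh{E'}_k$ for some $E'\subset E$. The slope of an induced subsheaf is a logarithmic derivative of a Hilbert polynomial, so Gieseker stability of $E$ is exactly what is needed to control it. Thus Theorem \ref{thm1} reduces to the following.

\begin{thm}\label{thm2}
For $\mathcal B$ as above, there exist $k_0$ and a bounded family $\mathcal B'$ with the following property. If $k\geq k_0$, $E\in\mathcal B$ and $F\subset\wh E_k$ is a saturated subsheaf with $\mu(F)=\mu_{\max}(\wh E_k)$, then $F=\wh{E'}_k$ for a saturated subsheaf $E'\subset E$ that belongs to $\mathcal B'$.
\end{thm}

The choice of polarization on $\wh A$ matters. Let $H$ be any ample line bundle on $A$ and let $\mu_H$ be the slope for the polarization dual to $H$. Let $Y\subset A$ be a smooth subvariety of dimension $d\geq 1$, let $L$ now be any ample line bundle on $Y$, and let $V$ be a vector bundle on $Y$. For a subvariety $Z\subset Y$ of dimension $p\geq1$, put
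$$\gamma(Z)=p\,\frac{H\cdot L^{p-1}\cdot Z}{L^p\cdot Z}.$$

\begin{thm}\label{thm3}
\begin{enumerate}
\item Suppose that $\gamma(Z)<\gamma(Y)$ for all $Z\neq Y$, and that $V$ is slope stable with respect to the curve class $\gamma(Y)L^{d-1}-(d-1)H\cdot L^{d-2}$. Then $\wh V_k$ is $\mu_H$-semistable for $k\gg0$.
\item If $\gamma(Z)>\gamma(Y)$ for some $Z$, then $\wh V_k$ is $\mu_H$-unstable for $k\gg0$.
\end{enumerate}
\end{thm}

The inequalities in (1) are the numerical criterion for the J-equation of \cite{D1}. We do not decide the borderline case, and in (1) we prove only semistability. The proof rests on an asymptotic expansion. Let $\chi\in2\pi c_1(H)$ be the flat K\"ahler form. Choose a hermitian metric on $L$ with positive curvature $\omega$, and a hermitian metric $h$ on $V$. Let $\mathcal K_k$ be the mean curvature of the resulting $L^2$-metric on $\wh V_k$.

\begin{thm}\label{thm4}
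There exist a constant $\kappa>0$ and hermitian endomorphisms $A_j(\omega,h)$ of $V$ such that for every $q$, every $\xi\in\wh A$ and every $s\in H^0(V\otimes L^k\otimes\xi)$,
$$\langle\mathcal K_ks,s\rangle=-\frac{\kappa}{k}\int_Y\Big\langle\sum_{j=0}^qk^{-j}A_j\,s,\,s\Big\rangle\frac{\omega^d}{d!}+O(k^{-q-2})\|s\|^2 .$$
Moreover,
\begin{enumerate}
\item Each $A_j$ is a smooth function of a finite jet of $(\omega,h)$, and it does not depend on $\xi$.
\item For a real function $a(\omega)$ independent of $h$,
$$A_0=(\tr_\omega\chi)I_V,\qquad A_1=-\langle\chi,iF_h\rangle_\omega+a(\omega)I_V.$$
\item The error is uniform in $\xi$. It is also uniform when $\omega$ and $h$ vary in a family that is bounded in $C^\infty$ and bounded from below.
\end{enumerate}
\end{thm}

Our plan for Theorem \ref{thm3} is taken from Seyyedali's work on Chow stability of projective bundles \cite{S}. He integrates a metric along the fibres, expands the resulting equation in $k^{-1}$, and solves it to all orders as in \cite{D2}. The perturbations induced from the given stable bundle are handled by its Hermitian-Einstein metric. The others are handled by an operator $I-T$ whose kernel consists exactly of the induced ones.

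We follow this scheme closely, with the J-equation in place of constant scalar curvature. An almost Hermitian-Einstein metric then suffices, because slopes are rational numbers with denominators of polynomial size. For a singular sheaf we have no expansion. There we use the leading term of the Bergman kernel of a Hermitian-Einstein metric, as an inequality, together with a division into induced and non-induced objects. Macaulay's theorem on the growth of ideals plays a role loosely analogous to the invertibility of $I-T$.

In Section 2 we recall the transform and compute slopes. Theorem \ref{thm4} is proved in Section 3 and Theorem \ref{thm3} in Section 4. Section 5 contains the proof of Theorem \ref{thm2}, and does not depend on Sections 3 and 4. In Section 6 we deduce Theorem \ref{thm1} and Corollary \ref{cor1}.

Several other ideas are borrowed. The curvature formula in Section 3 is of the kind used by Berndtsson \cite{B}. Toeplitz expansions for the curvature of direct images are due to Ma and Zhang \cite{MZ}, and Finski \cite{F} applied their leading term to Harder--Narasimhan slopes. Lemma \ref{lemLPS} is the Le Potier--Simpson bound, sharpened by the covering trick that underlies \cite{JP}. Detecting stability through multiplication of sections is the method of \'Alvarez-C\'onsul and King \cite{AK}. The passage from $C^n$ to $\mathbb P^n$ is used by C.~Li \cite{Li} for Bridgeland stability. See \cite{MP} for the action of the transform on Bridgeland stability on threefolds, and \cite{Le}, \cite{W} for earlier metric interpretations of Gieseker stability of vector bundles.

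\section{Preliminaries}

Let $\mathcal P$ be the normalized Poincar\'e bundle on $A\times\wh A$. Suppose that $G$ is a coherent sheaf on $A$ with $H^i(G\otimes\xi)=0$ for all $i>0$ and all $\xi$. Then $\wh G=p_{2*}(p_1^*G\otimes\mathcal P)$ is a vector bundle with fibres $H^0(G\otimes\xi)$. If $E$ lies in a bounded family, this applies to $G=E\otimes L^k$ for all $k$ beyond a uniform bound. The derived functor is an equivalence \cite{Mu}.

For an ample line bundle $H$, let $\phi_H:A\to\wh A$ be the associated isogeny. The dual polarization is the rational class $\theta_H$ with $\phi_H^*\theta_H=c_1(H)$. It satisfies $\theta_H^n/n!=1/\chi(H)$. We normalize slopes on $\wh A$ by
$$\mu_H(F)=\frac{c_1(F)\cdot\theta_H^{n-1}}{\rk(F)\,\theta_H^n},$$
and write $\mu=\mu_L$. The mean curvature is normalized so that it equals the slope for a Hermitian-Einstein metric. We use the following facts from \cite[Section 3]{Mu} about $W_j=\wh{H^j}$, $j\geq1$.
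\begin{itemize}
\item $W_j$ has rank $j^n\chi(H)$, and $\phi_{H^j}^*W_j$ is a direct sum of copies of $H^{-j}$. In particular $\ch(W_j)=j^n\chi(H)e^{-\theta_H/j}$.
\item The translate of $W_j$ by $\phi_{H^j}(a)$ is $W_j\otimes\alpha_a$, where $a\mapsto\alpha_a$ is an isomorphism $A\to\Pic^0(\wh A)$.
\end{itemize}

\begin{lem}\label{lemslope}
For $G\neq0$ as above,
$$\mu_H(\wh G)=-\frac{\ch_{n-1}(G)\cdot H}{n\,\chi(G)}.$$
\end{lem}

\begin{proof}
Since the transform is an equivalence, $\chi(H^j,G)=\chi(W_j,\wh G)$ for all $j\geq1$. By Riemann--Roch both sides are polynomials in $j$. The left side is $\chi(G)-j\ch_{n-1}(G)\cdot H+\cdots$. The right side is $\rk(\wh G)(1+nj\mu_H(\wh G)+\cdots)$.
\end{proof}

Let $P_E(x)=\chi(E\otimes L^x)$ and let $p_E$ be its monic multiple. If $\dim E=d$, the lemma gives
\begin{equation}\label{eqslope}
\mu(\wh E_k)=-\frac1n\frac{P_E'(k)}{P_E(k)}=-\frac{d}{nk}+O(k^{-2}).
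\end{equation}

\begin{lem}\label{lemsign}
If $E$ and $E'$ have the same dimension, then for $k\gg0$ the numbers $\mu(\wh{E'}_k)-\mu(\wh E_k)$ and $p_{E'}(k)-p_E(k)$ have the same sign, zero included.
\end{lem}

\begin{proof}
The case $p_{E'}=p_E$ is clear. Otherwise $p_{E'}/p_E=1+ax^{-l}+\cdots$ with $a\neq0$ and $l\geq1$. By \eqref{eqslope} the difference of slopes is $\frac{al}{n}k^{-l-1}+\cdots$.
\end{proof}

A subsheaf $E'$ of a pure sheaf $E$ of dimension $d$ is saturated if $E/E'$ is zero or pure of dimension $d$. We use Grothendieck's lemma \cite[Lemma 1.7.9]{HL} in the following form. If $E$ varies in a bounded family, then the saturated subsheaves $E'$ for which the coefficient of $x^{d-1}$ in $p_{E'}$ is bounded from below form a bounded family, and so do the quotients $E/E'$.

\section{Asymptotic Expansion}

We keep the notation of Theorem \ref{thm4}. Identify the universal covers of $A$ and $\wh A$ by $\phi_H$. Choose linear coordinates $z_\nu$ on $A$ with $\chi=i\sum dz_\nu\wedge d\bar z_\nu$, and let $w_\nu$ be the corresponding coordinates on $\wh A$. The bundle $\mathcal P$ has a metric whose curvature is a nonzero constant multiple of $\sum(dz_\nu\wedge d\bar w_\nu+dw_\nu\wedge d\bar z_\nu)$. Each $\xi$ is flat for this metric. Put $\beta_\nu=d\bar z_\nu|_Y$, and let $\Box$ be the $\bar\partial$-Laplacian on $(0,1)$-forms with values in $V\otimes L^k\otimes\xi$.

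In local coordinates on $Y$ that are unitary at a given point, the Bochner--Kodaira formula reads
\begin{equation}\label{eqBK}
(\Box v)_{\bar b}=-\nabla_a\nabla_{\bar a}v_{\bar b}+kv_{\bar b}+\big((F_h)_{a\bar b}+\operatorname{Ric}_{a\bar b}\big)v_{\bar a}.
\end{equation}
Hence $\Box\geq k/2$ for large $k$.

\begin{lem}\label{lemcurv}
There is a constant $\kappa>0$, independent of $k$, $\omega$ and $h$, such that
$$\langle\mathcal K_ks,s\rangle=-\kappa\sum_\nu\langle\Box^{-1}(\beta_\nu s),\beta_\nu s\rangle.$$
\end{lem}

\begin{proof}
Regard $\wh V_k$ as a holomorphic subbundle of the bundle whose fibres are the smooth sections of $V\otimes L^k\otimes\xi$. The larger bundle has the unitary connection given by $\nabla_{w_\nu}$ and $\nabla_{\bar w_\nu}$. This connection is flat, since the curvature of $\mathcal P$ has no $dw\wedge d\bar w$ terms.

Extend $s$ to a local holomorphic section of $\wh V_k$. Let $u_\nu$ be the component of $\nabla_{w_\nu}s$ orthogonal to the holomorphic sections. By the Gauss formula, $\langle\mathcal K_ks,s\rangle$ is a fixed negative multiple of $\sum\|u_\nu\|^2$. Commuting $\bar\partial_Y$ with $\nabla_{w_\nu}$ shows that $\bar\partial_Yu_\nu$ is a fixed nonzero multiple of $\beta_\nu s$. Finally, the minimal solution of $\bar\partial u=\beta_\nu s$ has $\|u\|^2=\langle\Box^{-1}(\beta_\nu s),\beta_\nu s\rangle$.
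\end{proof}

For a holomorphic section $s$, let $D^js=\nabla_{a_1}\cdots\nabla_{a_j}s$. This is a symmetric tensor. If $f$ is a smooth section of $T^{*0,1}\otimes\operatorname{Sym}^jT^{1,0}\otimes\operatorname{End}V$, then contraction gives a $(0,1)$-form $f\cdot D^js$.

\begin{lem}\label{lembox}
We have $\|D^js\|\leq C_jk^{j/2}\|s\|$ and
$$\Box(f\cdot D^js)=(j+1)k\,f\cdot D^js+jk\,(\operatorname{div}f)\cdot D^{j-1}s+\sum_{l\leq j+1}f_l\cdot D^ls.$$
Here the $f_l$ are linear differential expressions in $f$ that do not depend on $k$ or $\xi$.
\end{lem}

\begin{proof}
The curvature $k\omega$ of $L^k$ is parallel. Commuting derivatives and using $\bar\partial s=0$, we get by induction
\begin{equation}\label{eqcomm}
\nabla_{\bar b}D^js=-k\sum_{i=1}^jg_{a_i\bar b}\,\nabla_{a_1}\cdots\wh{\nabla_{a_i}}\cdots\nabla_{a_j}s+\sum_{l<j}c_{jl}\cdot D^ls.
\end{equation}
The tensors $c_{jl}$ involve only the curvatures of $\omega$ and $h$ and their derivatives. The norm estimate follows by induction from \eqref{eqcomm} and one integration by parts. The formula follows by inserting \eqref{eqcomm} into \eqref{eqBK}.
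\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Fix $\beta=\beta_\nu$. We solve $\Box v=\beta s$ by a formal sum of terms $k^{-i}f\cdot D^js$. Give such a term the weight $i-j/2$. By Lemma \ref{lembox}, a term of weight $\varpi$ has norm $O(k^{-\varpi})\|s\|$.

Begin with $v=k^{-1}\beta s$. If $k^{-i}f\cdot D^js$ is a term of least weight in $\beta s-\Box v$, add $\frac1{j+1}k^{-i-1}f\cdot D^js$ to $v$. By Lemma \ref{lembox} this removes that term and creates only terms whose weight is larger by at least $1/2$. After finitely many steps all error terms have weight at least $q+1$. Then
$$\|v-\Box^{-1}(\beta s)\|=O(k^{-q-2})\|s\|,$$
and further steps would add only terms with $i\geq q+2$.

Since $\bar\partial s=0$, integrating by parts $j$ times gives
$$\int_Y\langle f\cdot D^js,\beta s\rangle\,\omega^d=\int_Y\langle f's,s\rangle\,\omega^d,$$
where $f'$ is, up to sign, the $j$-fold divergence of the contraction of $f$ with $\bar\beta$. Now sum over $\nu$ and use Lemma \ref{lemcurv}. As $\langle\mathcal K_ks,s\rangle$ is real, we may replace each coefficient by its hermitian part. This gives the expansion, together with (1) and (3).

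The term $k^{-1}\beta s$ gives $A_0=\sum|\beta_\nu|^2=\tr_\omega\chi$. By \eqref{eqBK}, the first error $\beta s-\Box(k^{-1}\beta s)$ consists of $-k^{-1}(F_h)_{a\bar b}\beta_{\bar a}s$ and of terms whose coefficients are scalar and independent of $h$. Later errors with $i=1$ come only from the divergence term of Lemma \ref{lembox}, applied to these scalar coefficients. Thus the only term of $v$ with $i=2$ whose coefficient involves $h$ is $-k^{-2}(F_h)_{a\bar b}\beta_{\bar a}s$. This proves (2).
\end{proof}

\section{Constructing Almost Hermitian-Einstein Metrics}

Assume the hypotheses of Theorem \ref{thm3}(1). The inequalities $\gamma(Z)<\gamma(Y)$ for all $Z\neq Y$ are equivalent to the existence of a K\"ahler form $\omega\in2\pi c_1(L)$ with
\begin{equation}\label{eqJ}
\tr_\omega\chi=\gamma(Y).
\end{equation}
This was conjectured in \cite{LS}, and proved in \cite{DP} and \cite{So} following \cite{C}. Fix such an $\omega$ and put
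$$\Psi=\gamma(Y)\,\omega^{d-1}-(d-1)\chi\wedge\omega^{d-2}.$$
For any $(1,1)$-form $\alpha$, \eqref{eqJ} gives
\begin{equation}\label{eqPsi}
\langle\chi,\alpha\rangle_\omega\,\omega^d=d\,\alpha\wedge\Psi.
\end{equation}
So $\Psi$ is closed and positive. For $d\geq2$ it is the $(d-1)$-th power of a Gauduchon metric. A bundle that is slope stable for a Gauduchon metric has a Hermitian-Einstein metric \cite{LY}. For $d=1$ this is the Narasimhan--Seshadri theorem. Hence $V$ has a metric $h$ for which $\langle\chi,iF_h\rangle_\omega$ is a constant multiple of $I_V$.

\begin{lem}\label{lemlin}
Let $\mathcal L\eta=-\langle\chi,i\partial\bar\partial\eta\rangle_\omega$ and $\mathcal M\Phi=\langle\chi,i\bar\partial\partial_h\Phi\rangle_\omega$. The image of $\mathcal L$ consists of the real functions of mean zero. The operator $\mathcal M$ is invertible on trace-free hermitian endomorphisms of $V$.
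\end{lem}

\begin{proof}
Both operators are elliptic. The operator $\mathcal M$ is the derivative of $\langle\chi,iF\rangle_\omega$ along the metrics $he^{t\Phi}$. Since this endomorphism is scalar at $t=0$, $\mathcal M$ preserves trace-free hermitian endomorphisms. By \eqref{eqPsi} and $d\Psi=0$, we can integrate by parts. Thus both operators are self-adjoint, and their kernels consist of constants and of holomorphic endomorphisms, respectively. A stable bundle is simple, so the lemma follows.
\end{proof}

\begin{thm}\label{thmalmost}
For every $q$ there are hermitian metrics on the bundles $\wh V_k$ and real numbers $\lambda_k$ such that $|\mathcal K_k-\lambda_kI|=O(k^{-q-2})$ in operator norm, uniformly on $\wh A$.
\end{thm}

\begin{proof}
We use the $L^2$-metrics defined by
$$\omega_k=\omega+i\partial\bar\partial\sum_{j=1}^qk^{-j}\eta_j,\qquad h_k=he^{\Phi},\qquad\Phi=\sum_{j=1}^{q-1}k^{-j}\Phi_j,$$
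where the $\eta_j$ are real functions and the $\Phi_j$ are trace-free and $h$-hermitian. The endomorphism
$$e^{\Phi/2}\Big(\sum_{j=0}^qk^{-j}A_j(\omega_k,h_k)\Big)e^{-\Phi/2}$$
is $h$-hermitian and has a Taylor expansion in $k^{-1}$. Its constant term is $\gamma(Y)I_V$. The coefficient of $k^{-1}$ is $(\mathcal L\eta_1)I_V+A_1(\omega,h)$. Since $A_1(\omega,h)$ is scalar, Lemma \ref{lemlin} provides $\eta_1$ that makes this coefficient constant.

For $2\leq j\leq q$, the coefficient of $k^{-j}$ is
$$(\mathcal L\eta_j)I_V-\mathcal M\Phi_{j-1}+R_j.$$
Here $R_j$ is hermitian and depends only on $\eta_1,\dots,\eta_{j-1}$ and $\Phi_1,\dots,\Phi_{j-2}$. The conjugation contributes no term in $\Phi_{j-1}$, because $A_0(\omega_k,h_k)$ and $A_1(\omega,h)$ are scalar. By Lemma \ref{lemlin} we can choose $\Phi_{j-1}$ to cancel the trace-free part of $R_j$, and $\eta_j$ to make the trace constant.

Thus $\sum_{j\leq q}k^{-j}A_j(\omega_k,h_k)$ is a constant multiple of $I_V$ up to $O(k^{-q-1})$. The uniform expansion of Theorem \ref{thm4} finishes the proof.
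\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(1) Apply Theorem \ref{thmalmost} with $q=2d$. By the Chern--Weil formula, every subsheaf $F\subset\wh V_k$ satisfies
$$\mu_H(F)\leq\mu_H(\wh V_k)+O(k^{-2d-2}).$$
A fixed multiple of $\theta_H$ is integral, and $\rk\wh V_k=O(k^d)$. So if the two slopes are different, they differ by at least a fixed positive multiple of $k^{-2d}$. Hence $\mu_H(F)\leq\mu_H(\wh V_k)$ for large $k$.

(2) For large $k$ the bundle $\wh{(V|_Z)}_k$ is a quotient of $\wh V_k$. By Lemma \ref{lemslope}, its slope is $-\gamma(Z)/(nk)+O(k^{-2})$. The slope of $\wh V_k$ is $-\gamma(Y)/(nk)+O(k^{-2})$, which is larger.
\end{proof}

\begin{ex}
Let $Y=C\times C\subset A=J\times J$, where $C$ has genus at least two and $J$ is its Jacobian. Let $D$ be the pullback of the theta divisor by the difference map $A\to J$, and take $L=H+lD$. The diagonal $Z\subset Y$ has $D\cdot Z=0$, so $\gamma(Z)=1$. On the other hand $D^2\cdot Y>0$, so $\gamma(Y)\to0$ as $l\to\infty$. For large $l$ the bundles $\wh{(\OO_Y)}_k$, $k\gg0$, are therefore $\mu_H$-unstable. Thus Theorem \ref{thm1} fails for an arbitrary polarization of $\wh A$.
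\end{ex}

\section{Proof of Theorem \ref{thm2}}

Replace $L$ by $L^3$, and $\mathcal B$ by the family of sheaves $E\otimes L^i$ with $E\in\mathcal B$ and $0\leq i\leq2$. This only rescales slopes. So we may assume that $L\otimes\xi$ is very ample for every $\xi$. In this section $\theta=\theta_L$, $W_j=\wh{L^j}$, $E(k)=E\otimes L^k$ and $x_+=\max(x,0)$.

The first step is to convert slopes into bounds for the multiplication of sections.

\begin{lem}\label{lemLPS}
Let $G$ be a torsion-free sheaf on $\wh A$. For general $\alpha\in\Pic^0(\wh A)$,
$$h^0(G\otimes\alpha)\leq\rk(G)\,\mu_{\max}(G)_+^n\,\frac{\theta^n}{n!}.$$
\end{lem}

\begin{proof}
Filter $G$ by stable factors and pass to their reflexive hulls. We may thus assume that $G$ is stable and reflexive. By \cite[Theorems 2 and 3]{BS}, $G$ has an admissible Hermitian-Einstein metric on its locally free locus, and holomorphic sections have locally bounded norm for such a metric. Pull it back to $G_N=[N]^*G$, where $[N]$ is multiplication by $N$.

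Fix $\lambda>\mu(G)_+$. Take linear coordinates $w$, centred at a point where $G_N$ is locally free, in which $\theta$ is represented by $\frac i2\sum dw_\nu\wedge d\bar w_\nu$. The mean curvature of $G_N$ is at most $N^2\lambda$. So for $s\in H^0(G_N)$, the function $\log|s|^2+\pi N^2\lambda|w|^2$ is subharmonic off the singular set. It is locally bounded above, so it extends subharmonically across that set. Apply the mean value inequality to its exponential on spheres, and integrate over an embedded ball $B$ of fixed radius. We get
$$|s(0)|^2\int_Be^{-\pi N^2\lambda|w|^2}\leq\|s\|^2_{L^2}.$$
The integral is $(1+o(1))(N^2\lambda)^{-n}$ as $N\to\infty$. Hence the Bergman endomorphism $\sum s_i\otimes s_i^*$ of $G_N$ is at most $(1+o(1))(N^2\lambda)^nI$. Integrating its trace gives
$$h^0(G_N)\leq(1+o(1))\rk(G)N^{2n}\lambda^n\,\theta^n/n!.$$
On the other hand $h^0(G_N)=\sum h^0(G\otimes\alpha)$, where $\alpha$ runs over the $N^{2n}$ torsion points of order dividing $N$. By semicontinuity, each term is at least the generic value. Let $N\to\infty$ and then $\lambda\to\mu(G)_+$.
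\end{proof}

\begin{defn}
Let $F\subset\wh E_k$ be a subsheaf. For $\xi$ in the open set where $\wh E_k/F$ is locally free, let $F_\xi\subset H^0(E(k)\otimes\xi)$ be the fibre of $F$. For $\zeta$ in the same open set, define
\begin{align*}
F^+_\zeta&=\sum_\xi F_\xi\cdot H^0(L\otimes\zeta\otimes\xi^{-1})\subset H^0(E(k+1)\otimes\zeta),\\
F^{-j}_\zeta&=\{s\in H^0(E(k-j)\otimes\zeta):\ s\cdot H^0(L^j)\subset F_\zeta\}.
\end{align*}
\end{defn}

\begin{prop}\label{propgrowth}
Fix $j\geq1$. For general $\zeta$ the following hold.
\begin{enumerate}
\item If $F\neq0$, then $\dim F^+_\zeta\leq\rk(F)\,(1-\mu_{\min}(F))_+^n$.
\item If $Q=\wh E_k/F$ is torsion-free and nonzero, then
$$\operatorname{codim}F^{-j}_\zeta\leq\rk(Q)\,(1+j\mu_{\max}(Q))_+^n.$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $W$ be the pullback of $W_1$ by $\xi\mapsto\zeta\otimes\xi^{-1}$. Multiplication of sections defines a homomorphism $F\otimes W\to F^+_\zeta\otimes\OO$ whose image lies in no smaller constant subspace. Hence $\dim F^+_\zeta\leq h^0(F^*\otimes W^*)$.

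The bundle $W$ becomes a sum of copies of one line bundle on an isogenous variety, and isogenies preserve semistability. Therefore $\mu_{\max}(F^*\otimes W^*)=1-\mu_{\min}(F)$. For general $\zeta$, $W$ is the twist of a fixed bundle by a general element of $\Pic^0(\wh A)$. Now apply Lemma \ref{lemLPS}, noting that $\rk(W)\theta^n/n!=1$.

(2) Let $W$ be the pullback of $W_j$ by $\xi\mapsto\xi\otimes\zeta^{-1}$. Multiplication by $s\in H^0(E(k-j)\otimes\zeta)$ defines a homomorphism $W\to\wh E_k\to Q$. If it vanishes, then evaluation at $\xi=\zeta$ shows that $s\in F^{-j}_\zeta$. So the codimension is at most $h^0(Q\otimes W^*)$. Apply Lemma \ref{lemLPS} again, with $\mu_{\max}(Q\otimes W^*)=\mu_{\max}(Q)+1/j$ and $\rk(W)\theta^n/n!=j^n$.
\end{proof}

The second step is a lower bound for the growth of spaces of rational functions. Let $\KK=\mathbb C(t_1,\dots,t_d)$, and let $S_j\subset\KK$ be the space of polynomials of degree at most $j$.

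\begin{defn}
Let $U$ be a finite dimensional complex subspace of a $\KK$-vector space $\EE$ of dimension $e$. Its \emph{size} and \emph{growth} at level $k$ are
$$|U|=\frac{d!}{k^d}\dim U,\qquad\Delta(U)=\frac{(d-1)!}{k^{d-1}}\big(\dim S_1U-\dim U\big).$$
A complete flag of $\KK$-subspaces of $\EE$ induces a filtration of $U$. We denote the sizes of the graded pieces by $\tau_1,\dots,\tau_e$.
\end{defn}

If $\EE'\subset\EE$ is a $\KK$-subspace and $\bar U$ is the image of $U$ in $\EE/\EE'$, then $S_1(U\cap\EE')\subset S_1U\cap\EE'$. Hence
\begin{equation}\label{eqsuper}
\Delta(U)\geq\Delta(U\cap\EE')+\Delta(\bar U).
\end{equation}

\begin{lem}\label{lemMac}
\begin{enumerate}
\item For any complete flag, $\Delta(U)\geq\sum_{\tau_i>0}\tau_i^{1-1/d}$.
\item If $M\subset S_l^{\oplus b}$ has codimension $q=O(l^{d-1})$, then $S_1M\subset S_{l+1}^{\oplus b}$ has codimension at most $q\big(1+\frac{d-1}{l}+O(l^{-2})\big)$.
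\end{enumerate}
\end{lem}

\begin{proof}
Put $B(x)=\binom{x+d}{d}$. We first show that for $U\subset\KK$ and real $x\geq0$,
\begin{equation}\label{eqMac}
\dim U=B(x)\quad\Longrightarrow\quad\dim S_1U\geq B(x+1).
\end{equation}
After clearing denominators, $U$ is a space of forms of one degree in $d+1$ variables. Write $\dim U=\binom{a_d}{d}+\dots+\binom{a_i}{i}$ with $a_d>\dots>a_i\geq i\geq1$. By Macaulay's theorem (\cite{Mac}, \cite{G}), lexicographic segments have the least growth, and this gives
$$\dim S_1U-\dim U\geq\binom{a_d}{d-1}+\dots+\binom{a_i}{i-1}.$$
The right side is the Kruskal--Katona number, the least size of the shadow of a family of $\dim U$ sets with $d$ elements. By Lov\'asz's form of that theorem \cite[Problem 13.31]{Lo}, it is at least $\binom{x+d}{d-1}=B(x+1)-B(x)$. This proves \eqref{eqMac}.

(1) We have $B(x+1)-B(x)=\frac{d}{x+1}B(x)$ and $(x+1)^d\leq d!\,B(x)$. So \eqref{eqMac} gives $\Delta(U)\geq|U|^{1-1/d}$ for $0\neq U\subset\KK$. The general case follows from \eqref{eqsuper}.

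(2) Using the coordinate flag, we reduce to $b=1$. Then $\dim M=B(x)$ with $l-O(1)\leq x\leq l$. The derivative $B'$ has $d-1$ roots, all real and less than $-1$. Hence $B'(u+1)\leq(1+\frac1{x+1})^{d-1}B'(u)$ for $u\geq x$. Integrating from $x$ to $l$, we get
$$B(l+1)-B(x+1)\leq\Big(1+\frac1{x+1}\Big)^{d-1}\big(B(l)-B(x)\big).$$
Now use \eqref{eqMac}.
\end{proof}

In the next lemma, the implied constants in the conclusion depend only on $d$, $e$ and the implied constants in the hypotheses.

\begin{lem}\label{lemdich}
Suppose that $U\neq0$ and $\Delta(U)\leq(1+O(k^{-1}))|U|$. Suppose also that $\tau_i\leq1+O(k^{-1})$ for all $i$, for a given flag. Then each $\tau_i$ is either $O(k^{-1})$ or $1+O(k^{-1})$, and the largest one is $1+O(k^{-1})$.
\end{lem}

\begin{proof}
By Lemma \ref{lemMac}(1),
$$\sum_{\tau_i>0}(\tau_i^{1-1/d}-\tau_i)\leq O(k^{-1})|U|.$$
Each term is at least $-O(k^{-1})\tau_i$, so each term is at most $O(k^{-1})|U|$. The largest $\tau_i$ is at least $|U|/e$, so it satisfies $\tau_i^{-1/d}\leq1+O(k^{-1})$. For the others, use $|U|=O(1)$ and the inequality $\tau^{1-1/d}-\tau\geq\tau(1-\tau)/d$ for $0<\tau\leq1$.
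\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
All implied constants depend only on $(A,L)$ and $\mathcal B$, and $k$ is large in terms of them. The sheaf $F$ is semistable. We may assume that $Q=\wh E_k/F$ is nonzero, and then $\mu_{\max}(Q)\leq\mu(F)$. Put $\nu=-\mu(F)$. By \eqref{eqslope},
\begin{equation}\label{eqnu}
\nu\leq\frac{d}{nk}+O(k^{-2}).
\end{equation}

Let $Y$ be the support of $E$, with the scheme structure given by the annihilator. Choose $x_0,\dots,x_d\in H^0(L)$ with no common zero on $Y$. They define a finite map $\pi:Y\to\mathbb P^d$. Put $t_i=x_i/x_0$. For $\zeta\in\wh A$, the sheaf $\pi_*(E\otimes\zeta)$ is torsion-free, say of rank $e$. Its Hilbert polynomial is $P_E$ and its regularity is bounded, so these sheaves form a bounded family \cite[Lemma 1.7.6]{HL}. Hence there is an embedding
$$\pi_*(E\otimes\zeta)\subset\OO(c)^{\oplus e}$$
with $c$ depending only on $\mathcal B$.

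The embedding identifies the generic stalk $\EE$ of this sheaf with $\KK^e$. After division by powers of $x_0$, it identifies $H^0(E(l)\otimes\zeta)$ with a subspace of $S_{l+c}^{\oplus e}$. The space $\EE$ is also a module over the product $R$ of the local rings of $Y$ at its generic points. Since $L$ is very ample, $R$ is generated over $\KK$ by the elements $\sigma/x_0$ with $\sigma\in H^0(L)$. The $R$-submodules of $\EE$ correspond to the saturated subsheaves of $E$.

Put $\delta=1/(2de)$ and $j=\lfloor\delta k\rfloor$. Fix a general $\zeta$, and write $U=F_\zeta$ and $U^+=F^+_\zeta$.

\medskip
\emph{Step 1. The size of $U$ is close to an integer.}
We have $U\subset S_1U\subset U^+$. So Proposition \ref{propgrowth}(1) and \eqref{eqnu} give $\nu\geq0$ and
\begin{equation}\label{eqtight}
|U^+|\leq(1+O(k^{-1}))|U|,\qquad\Delta(U)\leq(1+O(k^{-1}))|U|.
\end{equation}
For the coordinate flag of $\KK^e$, the graded pieces of $U$ lie in $S_{k+c}$. Thus Lemma \ref{lemdich} applies. Let $I$ be the set of indices with $\tau_i=1+O(k^{-1})$, let $J$ be its complement, and let $m=\#I\geq1$. Then
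\begin{equation}\label{eqm}
|U|=m+O(k^{-1}),\qquad|U\cap\KK^J|=O(k^{-1}).
\end{equation}
The second estimate holds because each graded piece of $U\cap\KK^J$ lies in a graded piece of $U$ with index in $J$.

\medskip
\emph{Step 2. Most of $U$ lies in a $\KK$-subspace of dimension $m$.}
For $i\in I$, let $U_i=U\cap\KK^{J\cup\{i\}}$, and let $\bar U_i$ be the image of $U$ in $\KK^{I\setminus\{i\}}$. We have
$$|U_i|\leq1+O(k^{-1}),\qquad|\bar U_i|\leq m-1+O(k^{-1}).$$
The two sizes add up to $|U|$, so both bounds are equalities up to $O(k^{-1})$. Lemma \ref{lemMac}(1) gives $\Delta(\bar U_i)\geq m-1-O(k^{-1})$. Therefore \eqref{eqsuper} and \eqref{eqtight} give $\Delta(U_i)\leq1+O(k^{-1})$.

Now consider $M=F^{-j}_\zeta\subset S_{k-j+c}^{\oplus e}$. Since $\mu_{\max}(Q)\leq-\nu\leq0$, Proposition \ref{propgrowth}(2) shows that $M$ has codimension at most $\rk Q$ in $H^0(E(k-j)\otimes\zeta)$. Hence
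$$|M|\geq e(1-\delta)^d-(e-m)-O(k^{-1}).$$
The image of $M$ in $\KK^{I\setminus\{i\}}$ has size at most $(m-1)(1-\delta)^d+O(k^{-1})$. As $(1-\delta)^d\geq1-\frac1{2e}$, the difference of these two bounds is at least $\frac12-O(k^{-1})$. So there is a nonzero $s_i\in M\cap\KK^{J\cup\{i\}}$.

By the definition of $M$, we have $S_js_i\subset U_i$. Therefore $|U_i\cap\KK s_i|\geq\delta^d-O(k^{-1})$. Apply Lemma \ref{lemdich} to $U_i$ and to a flag that begins with $\KK s_i$. The bounds on the graded pieces hold because $|U_i|=1+O(k^{-1})$. We obtain
$$|U\cap\KK s_i|=1+O(k^{-1}).$$
By \eqref{eqm}, the $i$-th coordinate of $s_i$ is nonzero. So $\EE'=\bigoplus_{i\in I}\KK s_i$ projects isomorphically onto $\KK^I$, and
\begin{equation}\label{eqfill}
|U\cap\EE'|=m+O(k^{-1}).
\end{equation}

\medskip
\emph{Step 3. The space $\EE'$ comes from a subsheaf in a bounded family.}
Let $\sigma\in H^0(L)$ be nonzero at the generic points of $Y$, and put $u=\sigma/x_0$. Both $U\cap\EE'$ and $u(U\cap\EE')$ lie in $U^+$, and all three spaces have size $m+O(k^{-1})$. Hence
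$$|U^+\cap\EE'\cap u\EE'|\geq m-O(k^{-1}).$$
A $\KK$-subspace of dimension $l$ projects injectively to some $l$ coordinates. It therefore meets $S_{k+c+1}^{\oplus e}$ in a space of size at most $l+O(k^{-1})$. It follows that $u\EE'=\EE'$. Such sections $\sigma$ span $H^0(L)$, so $\EE'$ is an $R$-submodule. Let $E'\subset E$ be the corresponding saturated subsheaf.

The sheaf $\pi_*(E'\otimes\zeta)$ embeds in $\OO(c)^{\oplus I}$. It thus has a filtration whose $m$ factors are nonzero subsheaves of $\OO(c)$, of degrees $c-a_l$ with $a_l\geq0$. By \eqref{eqfill},
$$\sum_lh^0\big(\OO(k+c-a_l)\big)\geq h^0(E'(k)\otimes\zeta)\geq(m-O(k^{-1}))\frac{k^d}{d!}.$$
This forces $a_l=O(1)$ for every $l$. So the degree of $\pi_*(E'\otimes\zeta)$ is bounded from below. By Grothendieck's lemma, $E'$ and $E''=E/E'$ lie in a bounded family $\mathcal B'$ that depends only on $\mathcal B$. For large $k$ we therefore have an exact sequence of vector bundles
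$$0\longrightarrow\wh{E'}_k\longrightarrow\wh E_k\longrightarrow\wh{E''}_k\longrightarrow0.$$

\medskip
\emph{Step 4. We have $F\subset\wh{E'}_k$.}
Let $\bar F$ be the image of $F$ in $\wh{E''}_k$. For general $\xi$, choose $\sigma\in H^0(L\otimes\zeta\otimes\xi^{-1})$ that is nonzero at the generic points of $Y$. Multiplication by $\sigma$ is injective on $E''$. It embeds $\bar F_\xi$ in the image of $U^+$ in $\EE/\EE'$, which has size $O(k^{-1})$ by \eqref{eqtight}, \eqref{eqm} and \eqref{eqfill}. So $\rk\bar F=O(k^{d-1})$.

Suppose that $\bar F\neq0$. Since $F$ is semistable, $\mu_{\min}(\bar F)\geq-\nu$. For general $\zeta'$, regard $\bar U=\bar F_{\zeta'}$ as a subspace of the generic stalk of $\pi_*(E''\otimes\zeta')$. Proposition \ref{propgrowth}(1) and \eqref{eqnu} give $\Delta(\bar U)\leq(1+O(k^{-1}))|\bar U|$. Since $|\bar U|=O(k^{-1})$, this contradicts the last assertion of Lemma \ref{lemdich}.

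\medskip
\emph{Step 5. We have $F=\wh{E'}_k$.}
Otherwise $\wh{E'}_k/F$ is a nonzero torsion-free sheaf. Its rank is $O(k^{d-1})$, by \eqref{eqm} and the boundedness of $E'$. Let $Q'$ be its semistable quotient of least slope, and let $F'$ be the kernel of $\wh{E'}_k\to Q'$. Since $\mu(F)\geq\mu(\wh{E'}_k)$,
$$\mu(Q')\leq\mu(\wh{E'}_k/F)\leq\mu(\wh{E'}_k)=-\frac{d}{nk}+O(k^{-2}).$$
For general $\zeta'$, let $M'=(F')^{-1}_{\zeta'}\subset H^0(E'(k-1)\otimes\zeta')$, and let $q$ be its codimension. Proposition \ref{propgrowth}(2) gives
$$q\leq\rk(Q')\Big(1-\frac dk+O(k^{-2})\Big).$$

The regularity of $\pi_*(E'\otimes\zeta')$ is bounded. So there is a map from $\OO(-a)^{\oplus b}$ onto this sheaf, with $a$ and $b$ bounded, that is surjective on sections in all degrees at least $a$. Apply Lemma \ref{lemMac}(2) to the preimage of $M'$ in $S_{k-1-a}^{\oplus b}$. Since $S_1M'\subset F'_{\zeta'}$, we get
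$$\rk(Q')\leq q\Big(1+\frac{d-1}{k}+O(k^{-2})\Big).$$
The two inequalities give $1\leq1-k^{-1}+O(k^{-2})$. This is false for large $k$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Enlarge the family $\mathcal B'$ of Theorem \ref{thm2} so that it contains every saturated subsheaf $E'$ of a member $E$ of $\mathcal B$ with $p_{E'}(x)\geq p_E(x)$ for $x\gg0$. It remains bounded by Grothendieck's lemma. Only finitely many Hilbert polynomials occur in $\mathcal B$ and $\mathcal B'$. So we can choose $k_0$ such that Lemma \ref{lemsign} holds for all of them when $k\geq k_0$. We can also arrange that, for saturated $E'\subsetneq E$ in $\mathcal B'$, the bundle $\wh{E'}_k$ is a proper subbundle of $\wh E_k$.

If $E$ is not semistable, or not stable, then some saturated $E'\in\mathcal B'$ violates the corresponding inequality. By Lemma \ref{lemsign}, $\wh{E'}_k$ violates the same inequality for slopes.

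Conversely, let $F\subset\wh E_k$ be saturated of maximal slope. By Theorem \ref{thm2}, $F=\wh{E'}_k$ with $E'\in\mathcal B'$. If $E$ is semistable, then Lemma \ref{lemsign} gives $\mu(F)\leq\mu(\wh E_k)$, so $\wh E_k$ is semistable. If $E$ is stable, then equality forces $E'=E$, so $\wh E_k$ is stable.

For polystability, increase $k_0$ so that the stable case also holds for the members of $\mathcal B'$ of dimension $d$. Suppose that $E=\bigoplus E_i$ with $E_i$ stable and $p_{E_i}=p_E$. Then $\wh E_k$ is the sum of the stable bundles $\wh{(E_i)}_k$, and these have equal slopes. Conversely, suppose that $\wh E_k=\bigoplus F_i$ with $F_i$ stable of equal slopes. By Theorem \ref{thm2}, $F_i=\wh{(E_i)}_k$. Each $E_i$ is stable, and $p_{E_i}=p_E$ by Lemma \ref{lemsign}. The map $\bigoplus E_i\to E$ induces an isomorphism of transforms, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
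A vector bundle admits a Hermitian-Einstein metric if and only if it is slope polystable \cite{UY}. The map $f$ is finite and flat, so $f^*E$ is pure. By Theorem \ref{thm1}, it suffices to show that $E$ is Gieseker polystable if and only if $f^*E$ is.

Let $\Gamma$ be the Galois group of $f$. The map $f$ is \'etale over the generic points of the support of $E$. Hence the $\Gamma$-invariant saturated subsheaves of $f^*E$ are exactly the sheaves $f^*E'$ with $E'\subset E$ saturated. By Riemann--Roch,
$$P_{E'}=\frac1{\deg f}\Big(\frac{D}{1-e^{-D}}\Big)^{n+1}P_{f^*E'},\qquad D=\frac{d}{dx}.$$
This operator preserves the degree of a polynomial and multiplies its leading coefficient by $1/\deg f$. So $f^*$ preserves the ordering of reduced Hilbert polynomials. The maximal destabilizing subsheaf of $f^*E$ is invariant. It follows that $E$ is semistable if and only if $f^*E$ is.

Suppose that $E$ is polystable. The socle of $f^*E$ is invariant, so it equals $f^*E'$ for some $E'$ with $p_{E'}=p_E$. Write $E=E'\oplus E''$. If $E''\neq0$, then $f^*E''$ has a nonzero socle, which is impossible. So $f^*E$ is polystable.

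Conversely, suppose that $f^*E$ is polystable, and let $E'\subset E$ satisfy $p_{E'}=p_E$. There is a retraction $f^*E\to f^*E'$. Its average over $\Gamma$ descends to a retraction $E\to E'$, because $(f_*f^*E)^\Gamma=E$ and likewise for $E'$. Thus $E$ is polystable.
\end{proof}

\end{document}
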